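\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{review}[theorem]{Review}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bG}{\mathbf{\Gamma}}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\bP}{\mathbf{\Pi}}
\newcommand{\bD}{\mathbf{\Delta}}
\newcommand{\bL}{\mathbf{\Lambda}}
\newcommand{\bd}{\boldsymbol{\delta}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ot}{\mathrm{ot}}

\title{The least pointclass that reaches a cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
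Assume $\mathsf{ZF+AD+DC}$. Hjorth and Sargsyan showed that $\bd^1_{2n+2}$ does not inject into $\bS^1_{2n+2}$. We determine exactly which pointclasses $\lambda$ injects into, for every successor cardinal $\lambda$ in any scaled projective-like hierarchy whose first Suslin cardinal has countable cofinality. Each such $\lambda$ is an ultrapower by a measure $\mu$, and the $\mu$-limits of suitable sets form the least pointclass containing $\lambda$ distinct sets. This covers all $\sigma$-projective pointclasses, the hierarchy at every limit of Suslin cardinals of countable cofinality, and the first scaled hierarchy above every inductive-like Suslin pointclass.
\end{abstract}

Under determinacy, the lengths of the wellordered sequences that a pointclass contains are a measure of its complexity. We work in $\mathsf{ZF+AD+DC}$ throughout. A \emph{pointclass} is a collection of sets of reals closed under continuous preimages. Following \cite{Sar}, an ordinal $\lambda$ is \emph{$\bG$-reachable} if it injects into $\bG$, and \emph{$\bG$-unreachable} otherwise. The Borel sets reach $\omega_1$, and by the first theorem of the subject no smaller pointclass does.

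\begin{theorem}[Harrington \cite{Har}]
For every $\beta<\omega_1$, $\omega_1$ is $\bP^0_\beta$-unreachable.
\end{theorem}

For the cardinal $\bd^1_{2n+2}$, sequences of various kinds were excluded one after another. Kechris \cite{Kec} excluded pairwise disjoint nonempty $\bS^1_{2n+2}$ sets. Jackson excluded distinct $\bD^1_{2n+2}$ sets, and Jackson and Martin excluded strictly monotone sequences of $\bS^1_{2n+2}$ sets \cite{JacPart}. The general statement, conjectured by Kechris, was proved with inner model theory by Hjorth \cite{Hjo} for $n=0$ and by Sargsyan \cite{Sar} for all $n$.

\begin{theorem}[Hjorth, Sargsyan]\label{HS}
$\bd^1_{2n+2}$ is $\bS^1_{2n+2}$-unreachable.
\end{theorem}

Levinson, Neeman and Sargsyan \cite{LNS} proved the analogue for the inductive-like pointclasses of $L(\R)$. Levinson \cite{Lev} obtained bounds for a sequence of pointclasses between $\bS^1_{2n+2}$ and $\bD^1_{2n+3}$, and conjectured the analogue of Harrington's theorem for $\bD^1_3$. Each of these results concerns particular pointclasses. Here we fix a cardinal and characterize all the pointclasses that reach it.

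\begin{definition}\label{levels}
A \emph{level} is a cardinal $\delta=\kappa^+$, where $\kappa$ is a Suslin cardinal of cofinality $\omega$ (possibly $\kappa=\omega$). We write $S(\kappa)$ for the class of $\kappa$-Suslin sets, and $\bD_\delta$ for the class of sets that lie in $S(\kappa)$ together with their complements. The next level above $\delta$ is $\delta'$.

The level $\kappa^+$ is \emph{initial} if $\kappa=\omega$, or $\kappa$ is a limit of Suslin cardinals, or $\kappa$ is the next Suslin cardinal after one whose Suslin pointclass is closed under $\forall^\R$. A level is \emph{grounded} if it is one of $\delta,\delta',\delta'',\dots$ for an initial $\delta$.
\end{definition}

The first $\omega$ levels are the $\bd^1_{2n+1}$, with $\bD_{\bd^1_{2n+1}}=\bD^1_{2n+1}$. If $\mu$ is a measure on a level $\delta$, possibly principal, let $j_\mu(\delta)$ be the ultrapower of $\delta$ by $\mu$. Let $\bL_\mu$ be the pointclass of all sets
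\[
\lim\nolimits_\mu D_i=\{x:\{i<\delta: x\in D_i\}\in\mu\},
\]
where $(D_i:i<\delta)$ is a sequence from $\bD_\delta$.

\begin{theorem}\label{main}
Let $\delta$ be a grounded level and let $\lambda$ be a successor cardinal with $\delta\le\lambda<\delta'$. Then $\lambda=j_\mu(\delta)$ for some measure $\mu$ on $\delta$. For any such $\mu$ and every pointclass $\bG$, the following are equivalent.
\begin{enumerate}
\item $\lambda$ is $\bG$-reachable.
\item $\bL_\mu\subseteq\bG$.
\item There is a prewellordering of length $\lambda$ whose proper initial segments all lie in $\bG\cap\breve\bG$.
\item There is a $\lambda$-sequence of nonempty sets of reals, of any complexity, such that for any two terms some set in $\bG$ contains one and is disjoint from the other.
\end{enumerate}
\end{theorem}

Theorem \ref{HS} follows from the case $\lambda=\bd^1_{2n+2}$, $\bG=\bS^1_{2n+2}$, since there clause 3 contradicts Kechris's theorem on disjoint sets. The case $\lambda=\delta$ contains Harrington's theorem and Levinson's conjecture.

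\begin{corollary}\label{cor}
Let $\delta$ be a grounded level and let $\bG$ be any pointclass with $\bD_\delta\subseteq\bG\subsetneq\bD_{\delta'}$. The least $\bG$-unreachable ordinal is the least $j_\mu(\delta)$ such that $\bL_\mu\not\subseteq\bG$, and it is $\delta'$ if there is no such $\mu$. In particular, $\bG$ and $\bG\cap\breve\bG$ reach the same ordinals.
\end{corollary}

The first $\omega_1$ levels are grounded, and their classes $\bD_\delta$ exhaust the $\sigma$-projective sets. Grounded levels are also cofinal in every limit of Suslin cardinals of uncountable cofinality.

The main work is to show that every successor cardinal is an ultrapower. In the projective range, cardinals have been represented as ultrapowers by means of Jackson's descriptions \cite{Jac15,JK,JL}, which rest on an explicit list of the measures at lower levels. Below a general initial level no such list is known. Our proof uses only a bound on the \emph{number} of lower measures, and shows that this bound passes from one level to the next. It uses neither descriptions nor mice.

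Several ingredients are classical. The game in Lemma \ref{game} is Martin's; see \cite{Jac}, and \cite{Chan} for its use in uniformization. Analyzing measures by pressing down to points that lie in every club, and coding sets by means of this analysis, are ideas of Kunen \cite{Sol}, greatly extended by Jackson \cite{Jac15}. Lemma \ref{collapse} is a game version of the Martin tree \cite{Jac}. The order in Lemma \ref{wf} is a variant of Ketonen's \cite{Ket}. The strong partition property is obtained along the way; at the projective levels it is due to Martin and Jackson.

The theorem falls short of the following statement, which we have not been able to prove.

\begin{conjecture}
Assume $\mathsf{AD}^+$. For every uncountable successor cardinal $\lambda<\Theta$ there is a least pointclass that reaches $\lambda$.
\end{conjecture}

The cardinals left out are those above a limit of Suslin cardinals of uncountable cofinality and below the next initial level, if there is one.

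\section{Remarks, notation and terminology}

This section lists the published results that we use. Fix a level $\delta=\kappa^+$, and write $\bS=S(\kappa)$, $\bP=\breve\bS$ and $\bD=\bD_\delta$. Clubs are clubs in $\delta$.

\begin{review}\label{rlevel}\textbf{Levels.} For the following see \cite[Sections 2 and 3]{Jac} and \cite{Mos}.
\begin{enumerate}
\item $\bS$ has a universal set and is closed under $\exists^\R$, countable unions and countable intersections. $\bP$ has the scale property, so $\bS$ has the separation property.
\item $\delta$ is regular and measurable. A regular $\bP$-norm on a $\bP$-complete set maps onto $\delta$ and is bounded on $\bS$ subsets. Wellfounded $\bS$ relations have rank less than $\delta$ (Kunen--Martin).
\item $\bD$ is the least family containing the open sets and closed under complements and unions of length $\kappa$ (Suslin, Martin).
\item If $(B_a:a<\kappa)$ are nonempty sets of reals, then some $\bS$ subset of their union meets each of them (the Coding Lemma).
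\item $S(\delta)$ is not closed under complements. The least Suslin cardinal $\kappa'>\delta$ exists and has cofinality $\omega$, and $\delta'=(\kappa')^+$.
\item If $\delta$ is initial, then every $\alpha<\kappa$ is the length of a prewellordering such that all sets projective in it lie in $\bD$. (In the third case of Definition \ref{levels}, take it from the envelope of the inductive-like class; see also \cite[Section 3]{JSS}.)
\end{enumerate}
Fix a tree $T$ on $\omega\times\kappa$ with $p[T]$ complete for $\bS$, and let $P=\R\setminus p[T]$. For $w\in P$ let $|w|$ be the rank of the root of $T_w$. Fix a regular $\bP$-scale $(\varphi_n)$ on $P$, and let $Q=\{y\in P:\varphi_0(y)<\kappa\}$. Then $Q\in\bD$.
\end{review}

\begin{review}\label{rmeas}\textbf{Measures.} A measure is a countably complete ultrafilter, and $f_*\mu$ is the image of $\mu$ under $f$. By theorems of Kunen (see \cite{Jac}), the measures on an ordinal $\alpha<\Theta$ can be wellordered, and every countably complete filter on $\alpha$ extends to a measure. This has two consequences.
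\begin{enumerate}
\item A countably complete filter on $\alpha$ is the intersection of the measures extending it.
\item If $\mathcal B\subseteq\wp(\alpha)$ contains a base for every measure on $\alpha$, then every $Z\subseteq\alpha$ is a countable union of members of $\mathcal B$. Otherwise some measure would contain $Z$ and no member of $\mathcal B\cap\wp(Z)$.
\end{enumerate}
A \emph{coupling} of two measures is a measure on the product that has them as marginals.

We say that there are \emph{few} objects of some kind if the set of them injects into $\kappa$. Inside a wellorderable set, a union of few sets with few members each has few members, because $\delta$ is regular. A wellorderable family of subsets of $\kappa$ has few members, because $\delta$ is measurable.
\end{review}

\begin{review}\label{rhom}\textbf{Weak homogeneity.} Let $U$ be a tree on $\omega\times\gamma$, where $\gamma\le\delta$, and let $(\mu_k:k<\omega)$ be measures on $\gamma^{<\omega}$. Say that $\mu_l$ \emph{extends} $\mu_k$ if $\mu_k$ is the image of $\mu_l$ under restriction to a strictly shorter length. In that case let $i_{kl}$ be the induced map between the ultrapowers. A \emph{certificate} for a real $x$ along $(\mu_k)$ is a sequence of ordinals $(\alpha_k)$ such that $\alpha_l<i_{kl}(\alpha_k)$ whenever $\mu_l$ extends $\mu_k$ and $U_x\in\mu_l$.

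If $U_x$ is wellfounded with rank function $r$ (put $r=0$ off $U_x$), then $\alpha_k=[r]_{\mu_k}$ is a certificate, whatever the $\mu_k$ are. Trees on ordinals below the supremum of the Suslin cardinals are weakly homogeneous \cite{MW}. Hence there is a sequence $(\mu_k)$ along which no member of $p[U]$ has a certificate.
\end{review}

\section{Tame families}

The results of this section hold at every level.

\begin{definition}
A sequence $(Z_x:x\in\R)$ of subsets of $\delta^{<\omega}$ is a \emph{tame listing} if $\{x:s\in Z_x\}\in\bD$ for each $s$. A family of relations on $\delta$ is \emph{tame} if all its members occur in one tame listing. Functions are identified with their graphs.
\end{definition}

A countable union of tame families is tame. The complements, countable unions and countable intersections of members of a tame family again form a tame family.

\begin{lemma}\label{ranks}
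Let $(W_x)$ be a tame listing of binary relations on some $\gamma<\delta$. For each $\eta<\delta$, the set of $x$ such that $W_x$ is wellfounded of rank $\eta$ is in $\bD$. If $X\in\bS$ and $W_x$ is wellfounded for all $x\in X$, then the ranks of these $W_x$ are bounded below $\delta$.
\end{lemma}
\begin{proof}
By induction on $\eta$ and Review \ref{rlevel}(3), the set of $x$ for which a given $\alpha<\gamma$ has $W_x$-rank less than $\eta$ is in $\bD$. This gives the first claim. For the second, code $\gamma$ by a $\bD$ prewellordering. The disjoint sum of the $W_x$ for $x\in X$ then becomes a wellfounded $\bS$ relation.
\end{proof}

In particular $w\mapsto|w|$ is bounded on $\bS$ subsets of $P$. It is unbounded on $P$, since $P\notin\bD$.

\begin{lemma}\label{kunen}
\begin{enumerate}
\item There are $g:\delta\to\delta$ and a tame listing $(V_x)$ of binary relations on $\delta$ with this property: for every $h:\delta\to\delta$ there is $x$ such that $V_x$ is wellfounded and $V_x\restriction g(i)$ has rank greater than $h(i)$ for all $i$.
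\item The club filter has a tame base consisting of clubs.
\item If $(\mathcal C_a:a<\kappa)$ are nonempty sets of clubs, then some club is contained in a member of each $\mathcal C_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $h$ is nondecreasing. Let I play $w$ and II play $w'$, and let II win if $w\notin P$, or if $w'\in P$ and $|w'|>h(|w|)$. By boundedness I has no winning strategy, so II has one, say $\tau$. Let $V_\tau$ be the tree of attempts to build a real $w$, a branch for $w$ through the tree of the scale $(\varphi_n)$, and a branch through $T_{\tau(w)}$. Identify its nodes with ordinals below $\delta$ by a fixed bijection. This defines a tame listing indexed by all strategies, and $V_\tau$ is wellfounded when $\tau$ wins. Let $g(i)$ be least such that for some $w\in P$ with $|w|\ge i$, all triples $(w\restriction n,(\varphi_k(w))_{k<n},t)$ with $n<\omega$ and $t\in\kappa^n$ are identified with ordinals below $g(i)$. Then $T_{\tau(w)}$ embeds in $V_\tau\restriction g(i)$, which proves 1.

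Let $C_x$ be the set of limit $\xi$ such that for all $i<\xi$, $V_x\restriction g(i)$ is wellfounded of rank less than $\xi$. The sets $C_x$ with $V_x$ wellfounded witness 2. For 3, the Coding Lemma gives a $\bS$ set $X$ of such $x$, containing for each $a$ some $x$ with $C_x$ inside a member of $\mathcal C_a$. By Lemma \ref{ranks}, $\bigcap_{x\in X}C_x$ contains a club.
\end{proof}

For $\rho\le\delta$, a \emph{$\rho$-coding} assigns to each real $x$ a partial function $f_x$ from $\omega\cdot\rho$ to $\delta$, so that:
\begin{itemize}
\item every total function is some $f_x$;
\item each set $\{x:f_x(\zeta)=\gamma\}$ is in $\bD$;
\item if $X\in\bS$ and $f_x(\zeta)$ is defined for all $x\in X$, then these values are bounded below $\delta$.
\end{itemize}
For total $f$ put $\hat f(i)=\sup_n f(\omega\cdot i+n)$.

\begin{lemma}\label{codings}
There is a $1$-coding. If $\rho\in\{\kappa,\delta\}$ and $\wp(\rho)$ is tame, then there is a $\rho$-coding.
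\end{lemma}
\begin{proof}
For $\rho=1$ let $f_x(n)=\varphi_0((x)_n)$. Otherwise list tamely all sequences $(W^\zeta_x:\zeta<\omega\cdot\rho)$, where $W^\zeta_x$ is a relation on $\kappa$ if $\rho=\kappa$, and on $g(\zeta)$ if $\rho=\delta$. We allow $W_x^\zeta$ to have any subset of that ordinal as its underlying set. Let $f_x(\zeta)$ be its rank if it is wellfounded. Lemma \ref{ranks} gives the last two requirements. The first is clear for $\rho=\kappa$, since $f$ is then bounded. For $\rho=\delta$, apply Lemma \ref{kunen}(1) to $f$, and restrict $V_x\restriction g(\zeta)$ to its points of rank less than $f(\zeta)$.
\end{proof}

\begin{lemma}[Martin]\label{game}
Given a $\rho$-coding and $R\subseteq\delta^\rho\times\R$, there is a club $C$ for which one of the following holds.
\begin{enumerate}
\item $R(\hat f,y)$ fails for all increasing $f:\omega\cdot\rho\to C$ and all $y$.
\item There is a continuous $\tau$ such that $R(\hat f_x,\tau(x))$ holds whenever $f_x$ is total, increasing and into $C$.
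\end{enumerate}
\end{lemma}
\begin{proof}
Let I play $x$ and II play $x',y$. If there is a least $\zeta$ at which $f_x$ or $f_{x'}$ is undefined, then II wins just in case $f_x(\zeta)$ is undefined. Otherwise II wins just in case $R(\hat f,y)$, where $f=\max(f_x,f_{x'})$.

Fix a winning strategy for either player. The plays of the opponent whose function is defined and at most $\gamma$ on $\zeta+1$ form a $\bD$ set. Against these plays the winner's function is defined at $\zeta$, so its value is below some $b(\zeta,\gamma)<\delta$. Let $C$ be the club of limit ordinals closed under $b$. If the opponent codes an increasing $f$ into $C$, then the winner's value at $\zeta$ is below $f(\zeta+1)$, so the outcome is $\hat f$. This gives 1 if I wins and 2 if II wins.
\end{proof}

A \emph{ladder system} on a set of ordinals assigns to each member an increasing cofinal $\omega$-sequence. Call $e:\rho\to\delta$ \emph{admissible} if it is increasing and continuous, and its values at nonlimit arguments carry a ladder system.

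\begin{corollary}\label{partition}
Suppose $\rho\in\{\kappa,\delta\}$ and there is a $\rho$-coding. For every set $A$ of admissible functions on $\rho$, there is a club such that $A$ contains all or none of the admissible functions into it.
\end{corollary}
\begin{proof}
An admissible function is determined by its values at nonlimit arguments. If these are limit points of $C$, they are enumerated by $\hat f$ for some increasing $f:\omega\cdot\rho\to C$. Apply Lemma \ref{game} to a relation that ignores $y$.
\end{proof}

The next proposition is the source of all our upper bounds. Its proof applies Lemma \ref{game} to codes that switch between two functions.

\begin{proposition}\label{upper}
Suppose there is a $\rho$-coding, $\mu$ is a measure on $\rho$, and $\lambda=j_\mu(\delta)$. Then $\bL_\mu$ has no complete set, and clauses 1 and 4 of Theorem \ref{main} fail for every pointclass $\bG\not\supseteq\bL_\mu$.
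\end{proposition}
\begin{proof}
The class $\bL_\mu$ is closed under Boolean operations and Borel preimages. Given $U\in\bL_\mu$, let $U_1$ be the join of $U$ and its complement, and let $(\phi_z)$ be the usual listing of the partial continuous functions. The set
\[
U'=\{z:\phi_z(z)\text{ is defined and is not in }U_1\}
\]
is in $\bL_\mu$, and it is Wadge reducible neither to $U$ nor to $\R\setminus U$. So there is no complete set.

Write $U'=\lim_\mu D_i$, and let $(B_\alpha:\alpha<\lambda)$ be nonempty sets of reals. We claim that there are $\alpha_0<\alpha_1$ and a continuous map sending $U'$ into $B_{\alpha_1}$ and $\R\setminus U'$ into $B_{\alpha_0}$. Define a new $\rho$-coding by
\[
f_{(x_0,x_1,z)}(\omega\cdot i+n)=
\begin{cases}
f_{x_1}(\omega\cdot i+n)&\text{if }z\in D_i,\\
f_{x_0}(\omega\cdot i+n)&\text{if }z\notin D_i.
\end{cases}
\]
Apply Lemma \ref{game} to this coding and to the relation $R(f,y)\Leftrightarrow y\in B_{[f]_\mu}$. The first alternative is impossible, so we obtain $C$ and $\tau$. Let $c$ enumerate $C$. For $k=0,1$ choose $x_k$ with
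\[
f_{x_k}(\omega\cdot i+n)=c(\omega\cdot(2\cdot i+k)+n),
\]
and put $\alpha_k=[\hat f_{x_k}]_\mu$. For every $z$, the function $f=f_{(x_0,x_1,z)}$ is total, increasing and into $C$. Moreover $[\hat f]_\mu$ is $\alpha_1$ if $z\in U'$ and $\alpha_0$ otherwise. So $z\mapsto\tau(x_0,x_1,z)$ proves the claim. It follows that no continuous preimage of $U$ or of $\R\setminus U$ separates $B_{\alpha_0}$ from $B_{\alpha_1}$.

Now take $U\in\bL_\mu\setminus\bG$. By Wadge's lemma every set in $\bG$ is Lipschitz reducible to $\R\setminus U$, so clause 4 fails. Suppose $(A_\alpha:\alpha<\lambda)$ are distinct members of $\bG$. Let $B_\alpha$ be the set of reals $y$ coding a Lipschitz reduction $\ell_y$ of $A_\alpha$ to $\R\setminus U$. If $r\in A_{\alpha_0}\triangle A_{\alpha_1}$, then $\{y:\ell_y(r)\in U\}$ separates the two sets $B_{\alpha_0}$ and $B_{\alpha_1}$. This is a contradiction.
\end{proof}

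The following lemma combines Martin's non-uniformization argument (see \cite[Section 3]{Jac}) with Kechris's uniformization of sets with large sections \cite{KecCat}.

\begin{lemma}\label{limits}
Let $(D_a:a<\kappa)$ be sets in $\bD$. There is one set in $\bD$ to which $\lim_\nu D_a$ is Wadge reducible for every measure $\nu$ on $\kappa$.
\end{lemma}
\begin{proof}
Let $N(x)$ consist of the sets $\{n:(y)_n\in D_a\}$ with $a<\kappa$ and $y\le_T x$. It is wellorderable, hence countable. The relation $R=\{(x,t):t\in 2^\omega\setminus N(x)\}$ is in $\bD$. Take a regular $\bP$-scale $(\psi_n)$ on $R$. Its norms have lengths below $\delta$, and their fibers are in $\bD$.

Recall that wellordered unions of meager sets are meager. So for each $x$ we can define $p_0\subsetneq p_1\subsetneq\cdots$ in $2^{<\omega}$, each time taking the first $p_n$ such that $\psi_n(x,\cdot)$ is constant on a comeager subset of the neighborhood of $p_n$. Let $F(x)=\bigcup_n p_n$. The scale property gives $(x,F(x))\in R$. By induction along Review \ref{rlevel}(3), $\bD$ is closed under category quantifiers. Hence $A=\{(x,n):n\in F(x)\}$ is in $\bD$.

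Suppose a continuous $\phi$ reduces $A$ to $\lim_\nu D_a$. Take $x$ computing $\phi$, and $y\le_T x$ with $(y)_n=\phi(x,n)$. By countable completeness, $F(x)=\{n:(y)_n\in D_a\}$ for $\nu$-almost all $a$. This contradicts $F(x)\notin N(x)$. By Wadge's lemma, $\R\setminus A$ is as required.
\end{proof}

\begin{definition}
The level $\delta=\kappa^+$ is \emph{good} if there are few measures on $\kappa$.
\end{definition}

\begin{proposition}\label{good}
\begin{enumerate}
\item If $\alpha\le\kappa$ and $\wp(\alpha)$ is tame, then there are few measures on $\alpha$.
\item If $\delta$ is good, then $\wp(\kappa)$ is tame.
\item Initial levels are good.
\end{enumerate}
\end{proposition}
\begin{proof}
1. Let $(Z_x)$ list $\wp(\alpha)$ tamely. The sets $\{x:Z_x\in\nu\}$ are distinct for distinct $\nu$. By Lemma \ref{limits} they are all reducible to one set in $\bD$. Apply Proposition \ref{upper} with $\rho=1$, where $\bL_\mu=\bD$ and $\lambda=\delta$.

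2. Let $U$ be universal for $\bS$. Call $x=(x_0,x_1)$ a code for $Z\subseteq\kappa$ if $U_{x_0}=\varphi_0^{-1}[Z]$ and $U_{x_1}=Q\setminus U_{x_0}$. Every $Z$ has a code. The Coding Lemma gives a $\bS$ set $X$ of codes such that any two distinct measures on $\kappa$ disagree on a set coded in $X$. By separation there is $D\in\bD$ with $D_x\cap Q=U_{x_0}$ for all $x\in X$. The set of $x$ for which $D_x\cap Q$ is a union of fibers of $\varphi_0$ is in $\bP$ and contains $X$. So it has a subset $X'\in\bD$ that contains $X$. Put $Z_x=\varphi_0[D_x\cap Q]$ for $x\in X'$, and $Z_x=\emptyset$ otherwise. This is a tame listing that separates measures. By Review \ref{rmeas}(1), the countable intersections of the $Z_x$ and their complements contain a base for each measure. Now apply Review \ref{rmeas}(2).

3. Let $\alpha<\kappa$, and take a prewellordering $\le^*$ as in Review \ref{rlevel}(6). By the Coding Lemma every subset of $\alpha$ is $\bS^1_1(\le^*)$ in the codes, so a universal set gives a tame listing of $\wp(\alpha)$. Since $\kappa$ has cofinality $\omega$, $\wp(\kappa)$ is tame, and 1 applies.
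\end{proof}

\section{The proof of Theorem \ref{main}}

From now on $\delta$ is a good level. We prove the conclusion of Theorem \ref{main} for $\delta$, and then show that $\delta'$ is good. By Proposition \ref{good}(3), this suffices.

\subsection{The main ideas of the proof}

Given a cardinal $\theta$, we take a minimal measure $\mu$ with $j_\mu(\delta)>\theta$ and count the ordinals below $j_\mu(\delta)$. An ordinal that is missing from the image of some club is a function of smaller ordinals in further ultrapowers, taken by measures on $\kappa$. Repeating this reduction, we reach finitely many ordinals that lie in the images of all clubs. We call such a tuple a generic frame.

By the partition property, the measure derived from a generic frame is determined by a measure on a set of size $\kappa$, the set of patterns. Goodness then shows that there are few generic frames. By the minimality of $\mu$, each frame that we need generates at most $\theta$ ordinals, and this gives $j_\mu(\delta)=\theta^+$. The same analysis, applied to measures on $j_\mu(\delta)$, shows that $\delta'$ is good.

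\subsection{Embeddings}

List the measures on $\kappa$ as $(\nu_c:c<\kappa)$, with $\nu_0$ principal. Put $\nu_c=\nu_0$ for $\kappa\le c<\delta$, and let $j_c$ be the ultrapower map of $\nu_c$. For $\xi<\delta$, the map $[f]\mapsto(\id,f)_*\nu_c$ injects $j_c(\xi)$ into the set of measures on $\kappa\times\xi$. Hence $j_c(\xi)<\delta$, and $j_c(\delta)=\delta$. Each $j_c$ is continuous at ordinals of cofinality $\omega$, so the common fixed points of the $j_c$ are unbounded in $\delta$.

\begin{definition}
An \emph{embedding} $J$ consists of an ordinal $J(\delta)$ and a set $J(Z)\subseteq J(\delta)^n$ for each $Z\subseteq\delta^n$, such that:
\begin{itemize}
\item[(E1)] $(\delta,<,Z_1,\dots,Z_m)$ and $(J(\delta),<,J(Z_1),\dots,J(Z_m))$ are always elementarily equivalent;
\item[(E2)] if ordinals $\beta_i<J(\delta)$, $i<\omega$, satisfy countably many statements $(\beta_{i_1},\dots,\beta_{i_n})\in J(Z)$, then some ordinals $\beta'_i<\delta$ satisfy all the corresponding statements $(\beta'_{i_1},\dots,\beta'_{i_n})\in Z$.
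\end{itemize}
A \emph{point} is a pair $(J,\beta)$ with $\beta<J(\delta)$. Its \emph{derived measure} is $\{Z:\beta\in J(Z)\}$. Derived measures of finite tuples are defined in the same way.
\end{definition}

By (E2), embeddings commute with countable unions. \L o\'s's theorem holds for wellordered structures, so the identity, ultrapower maps of measures on ordinals, and their finite compositions are embeddings. If $D$ is the derived measure of $(J,\beta)$, then $\{J(f)(\beta):f\in\delta^\delta\}$ has order type $j_D(\delta)$.

For $Z\subseteq\delta^n$ let $Z^+=\{(c,\vec\beta):\vec\beta\in j_c(Z)\}$. For $c<J(\delta)$ define
\[
(J*c)(Z)=\{\vec\beta:(c,\vec\beta)\in J(Z^+)\}.
\]
Then $J*c$ is an embedding with $(J*c)(\delta)=J(\delta)$. Indeed, (E1) transfers from the $j_c$, and (E2) follows by applying it first to $J$ and then to some $j_{c'}$. Note that $J*0=J$. For a finite sequence $\vec c$, define $J*\vec c$ by iteration. Write $(c,\xi)\mapsto j^J_c(\xi)$ for the image under $J$ of the function $(c,\xi)\mapsto j_c(\xi)$, and put
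\[
(J*c,\gamma)\prec(J,\beta)\quad\text{whenever}\quad\gamma<j^J_c(\beta).
\]

\begin{lemma}\label{wf}
The relation $\prec$ is wellfounded.
\end{lemma}
\begin{proof}
Suppose $(J,\beta_0)\succ(J*c_1,\beta_1)\succ(J*c_1*c_2,\beta_2)\succ\cdots$. This is expressed by countably many statements as in (E2) about the $\beta_k$ and $c_k$. So there is such a chain with $J=\id$, and we take one with $\beta_0$ least. Its tail starts at $(j_{c_1},\beta_1)$, where $\beta_1<j_{c_1}(\beta_0)$. By (E2) for $j_{c_1}$, there is a chain starting at some $(\id,\beta')$ with $\beta'<\beta_0$. This is a contradiction.
\end{proof}

\subsection{Generic frames}

The usual Martin tree is built from one weak homogeneity system. We need $\kappa$ many systems and cannot choose them, so we let a player of an open game supply them.

\begin{lemma}\label{collapse}
There are $\epsilon_0<\delta$ and a tame family $\mathcal R$ of partial functions with the following property. For every $h:\delta\to\delta$ there are $R_m\in\mathcal R$, $m<\omega$, such that whenever $\epsilon_0\le\xi<\delta$ and $\eta\le h(\xi)$,
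\[
\eta=R_m(\xi,a,c_0,\gamma_0,\dots,c_{m-1},\gamma_{m-1})
\]
for some $m$, some $a,c_l<\kappa$ and some $\gamma_l<j_{c_l}(\xi)$.
\end{lemma}
\begin{proof}
Fix a bijection $a\mapsto s_a$ from $\kappa$ to $\kappa^{<\omega}$, and use it to regard each $\nu_c$ as a measure on $\kappa^{<\omega}$. Let $T^a$ consist of the nodes of $T$ whose second coordinate is comparable with $s_a$. The scale $(\varphi_n)$ is bounded on $Q$, so it yields a sequence of trees $Y^a$ on $\omega\times\kappa$ with $p[Y^a]=\{y\in P:\varphi_0(y)<a\}$. Let $U^a$ be the tree whose section at $v=(w,y)$ is $T^a_w\cup Y^a_y$, and put
\[
P_a=\{(w,y):y\in p[Y^{a+1}]\text{ and }(w,y)\notin p[U^a]\}.
\]
Thus $(w,y)\in P_a$ if and only if $\varphi_0(y)=a$ and $T^a_w$ is wellfounded. For $v\in P_a$, let $\|v\|$ be the rank of the root of $U^a_v$.

By Lemma \ref{ranks}, applied for each $a$, the map $v\mapsto\|v\|$ is bounded on $\bS$ subsets of $\bigcup_aP_a$. By the same lemma, some $\epsilon_0\in[\kappa,\delta)$ bounds the ranks of the trees $Y^a_y$ with $\varphi_0(y)=a<\kappa$. Every $\xi<\delta$ is the rank of some node $s_a$ in some wellfounded $T_w$. So for each $\xi\ge\epsilon_0$ there are $a$ and $v\in P_a$ with $\xi\le\|v\|<\xi+\omega$.

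For a strategy $\tau$ of the second player on the integers, $a<\kappa$ and $\xi\ge\epsilon_0$, consider the following game $G(\tau,a,\xi)$. In round $k$, player A plays $c_k<\kappa$. Then player B plays the $k$th digits of $v=(w,y)$, ordinals $b_k,b'_k<\kappa$, and an ordinal $\alpha_k<j_{c_k}(\xi)+\omega$. The aim of B is that
\begin{itemize}
\item $(y,\vec b)$ is a branch of $Y^{a+1}$, and $(\tau(v),\vec b')$ is a branch of $T$;
\item $\vec\alpha$ is a certificate for $v$, with respect to $U^a$, along $(\nu_{c_k})$.
\end{itemize}
These are closed conditions. Call a position at the end of a round \emph{legal} if it shows no violation of them. Define ranks inductively: a legal position has rank at most $\eta$ if A has a move to which every legal reply has rank less than $\eta$. The ranks that occur form an initial segment of the ordinals.

Let $R^\tau_m$ send $\xi$, $a$ and a position of length $m$ to the rank of that position, if it has one. We put its arguments into the required form by coding $a$, the digits and the $b_k,b'_k$ as one ordinal below $\kappa$, and by using the canonical bijection between $j_c(\xi)+\omega$ and $j_c(\xi)$. Legality is clopen in $\tau$, and each game has few positions. So by induction on the rank, the functions $R^\tau_m$ form a tame family $\mathcal R$.

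Now let $h$ be given, and assume that it is nondecreasing. As in Lemma \ref{kunen}, boundedness gives $\tau$ such that $\tau(v)\in P$ and $|\tau(v)|>h(\|v\|)$ for all $v\in\bigcup_aP_a$. Then A wins each $G(\tau,a,\xi)$, by playing a sequence of measures along which no member of $p[U^a]$ has a certificate. Indeed, if B survived, we would have $v\in P_a$ and $\tau(v)\notin P$. Hence the initial position has a rank.

Given $\xi$, choose $a$ and $v\in P_a$ with $\xi\le\|v\|<\xi+\omega$. Whatever A plays, B can play $v$, a fixed branch $\vec b$, and the certificate given by the rank function of $U^a_v$. By induction, if such a position has a rank, then this rank is at least the rank of its node $\vec b'$ in $T_{\tau(v)}$. So the initial position has rank greater than $h(\xi)$, and every $\eta\le h(\xi)$ is the rank of some position.
\end{proof}

Let $K$ be the set of common fixed points of the $j_c$ that are at least $\epsilon_0$. Let $\epsilon=\min K$ and $\bar\beta=\min(K\setminus(\beta+1))$. For a point $(J,\beta)$, we compute $\bar\beta$ from $J(K)$. By (E1),
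\[
(J*c)(\epsilon)=J(\epsilon)\quad\text{and}\quad J(K)\subseteq(J*c)(K).
\]

\begin{definition}
A \emph{frame} for $J$ is a finite tuple
\[
x=(\vec a;\ \vec c_0,\gamma_0;\ \dots;\ \vec c_{m-1},\gamma_{m-1}),
\]
where $\vec a$ and the $\vec c_l$ are finite sequences from $J(\epsilon)$, and the $\gamma_l$ are limit ordinals below $J(\delta)$. It \emph{lies in} a club $C$ if $\gamma_l\in(J*\vec c_l)(C)$ for all $l$. It is \emph{generic} if it lies in every club.
\end{definition}

There are countably many shapes of frames. Frames are concatenated in the evident way, and this preserves genericity. If $c<J(\epsilon)$, a generic frame for $J*c$ becomes a generic frame for $J$ when $c$ is prefixed to $\vec a$ and to each $\vec c_l$.

\begin{lemma}\label{generation}
There is a tame family $\mathcal H$ of partial functions such that every point $(J,\beta)$ satisfies $\beta=J(H)(x)$ for some $H\in\mathcal H$ and some generic frame $x$ for $J$ with entries below $\bar\beta$.
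\end{lemma}
\begin{proof}
Start with $\mathcal R$, equality and $\{\epsilon\}$. Close under Boolean operations, rearrangement and addition of variables, quantifiers of the form $\exists\gamma<\bar\beta$, and $Z\mapsto Z^+$. Each operation preserves tameness, by Review \ref{rlevel}(3) and, for the last one, by Lemma \ref{limits}. Let $\mathcal H$ consist of the partial functions in the resulting family.

We use induction on $\prec$. If $\beta<J(\epsilon)$, or if $\beta\in J(C)$ for every club $C$, then $\beta$ by itself is a generic frame. If $\beta=J(\epsilon)$, use a constant function. Otherwise there is a club $C$ with least element $\epsilon$ such that $\beta\notin J(C)$. Let $\xi$ be the largest member of $J(C)$ below $\beta$. Apply Lemma \ref{collapse} to $h(\alpha)=\min(C\setminus(\alpha+1))$, and transfer its conclusion by $J$. We obtain
\[
\beta=J(R_m)(\xi,a,c_0,\gamma_0,\dots,c_{m-1},\gamma_{m-1}),
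\]
where $a,c_l<J(\kappa)$ and $\gamma_l<j^J_{c_l}(\xi)$.

The points $(J,\xi)$ and $(J*c_l,\gamma_l)$ precede $(J,\beta)$. By induction, $\xi=J(H')(x')$ and $\gamma_l=(J*c_l)(H_l)(x_l)$ for suitable functions and frames. Since $\gamma_l<j^J_{c_l}(\bar\beta)=\bar\beta$ and $\bar\beta\in(J*c_l)(K)$, all entries of these frames are below $\bar\beta$. Concatenate $a$, $x'$ and the frames $x_l$, with $c_l$ prefixed, to get $x$.

Define $H$ as follows. Compute $\xi$ by $H'$ and each $\gamma_l$ by $H_l^+$, apply $R_m$, and keep the value $\beta$ provided that $\xi$ and the $\gamma_l$ are below $\bar\beta$. Then $H\in\mathcal H$ and $\beta=J(H)(x)$.
\end{proof}

\subsection{Patterns}

We treat two cases together. Either $j=\id$ and $\rho=\kappa$, or $j=j_\mu$ for a measure $\mu$ on $\delta$ and $\rho=\delta$. Let $x$ be a frame for $j$, written as above, and put $J_l=j*\vec c_l$. An admissible $e:\rho\to\delta$ \emph{places $x$ at $\vec\theta$} if $\gamma_l=J_l(e)(\theta_l)$ for all $l$. The \emph{pattern} $p(x)$ is obtained from $x$ by replacing $\vec\gamma$ with the lexicographically least $\vec\theta$ at which $x$ can be placed. For a pattern $q$, let $e\cdot q$ be the frame obtained by replacing each $\theta_l$ with $J_l(e)(\theta_l)$.

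We write $\cl(Y)$ for the closure of $Y$ in $\delta$. An admissible function into a club, with domain less than $\rho$, can always be extended to an admissible function on $\rho$ into the same club.

\begin{lemma}\label{place}
Every frame for $j$ has a pattern. For every club $C$ there is a club $C^*$ such that each frame $x$ lying in $C^*$ equals $e\cdot p(x)$ for some admissible $e:\rho\to C$.
\end{lemma}
\begin{proof}
If $\rho=\delta$, the enumeration of the limit ordinals places every frame. Suppose $\rho=\kappa$. Take $\xi<\delta$ above all the $\gamma_l$, and write $\xi$ as an increasing union of sets $Y_n$ of size less than $\kappa$. Let $Z_n$ consist of the ordinals $y+\omega$ for $y\in Y_n$, together with the limit ordinals $\eta\in Y_n$ that are not limit points of any $Y_k$. For $\eta$ of the second kind, the ordinals $\sup(Y_k\cap\eta)$ are below $\eta$ and cofinal in it. So $Z_n$ carries a ladder system, and the enumeration of $\cl(Z_n)$ is admissible with domain less than $\kappa$. The sets $\cl(Z_n)$ increase and cover the limit ordinals below $\xi$. Hence for some $n$ we have $\gamma_l\in J_l(\cl(Z_n))$ for all $l$, and $x$ can be placed.

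Let $N(\eta)$ be the least limit point of $C$ above $\eta$, and let $C^*$ be the set of limit ordinals closed under $N$. Suppose $x=e\cdot p(x)$ lies in $C^*$, and put $e'(\zeta)=\sup_{\eta<e(\zeta)}N(\eta)$. This function is continuous, nondecreasing and into $C$, and it agrees with $e$ wherever $e(\zeta)\in C^*$. The ladder system for $e$ induces one on the values of $e'$ at nonlimit arguments. So the enumeration $e''$ of the range of $e'$ is admissible, and $e'=e''\circ\pi$ with $\pi(\zeta)\le\zeta$. Thus $e''$, extended if necessary, places $x$ at the ordinals $J_l(\pi)(\theta_l)\le\theta_l$. By minimality these are the $\theta_l$.
\end{proof}

A measure on the frames for $j$ is \emph{$j$-generic} if for each club $C$ it concentrates on frames lying in $C$.

\begin{lemma}\label{canon}
Suppose there is a $\rho$-coding, and the frames for $j$ have few patterns. Then every $j$-generic measure $E$ has as a base the sets
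\[
\{x:x\text{ lies in }C\text{ and }p(x)\in B\},\qquad C\text{ a club},\ B\in p_*E.
\]
Consequently there are few $j$-generic measures.
\end{lemma}
\begin{proof}
Let $Z\in E$. By Corollary \ref{partition} and Lemma \ref{kunen}(3), there is one club $C$ such that for every pattern $q$, the truth value of $e\cdot q\in Z$ is the same for all admissible $e$ into $C$. Let $B$ be the set of $q$ for which it is true. By Lemma \ref{place}, a frame lying in $C^*$ belongs to $Z$ just in case its pattern belongs to $B$. This proves the first claim. So $E$ is determined by $p_*E$, and by goodness there are few possibilities for $p_*E$.
\end{proof}

For $j=\id$ the hypotheses of Lemma \ref{canon} hold: there is a $\kappa$-coding by Proposition \ref{good}(2) and Lemma \ref{codings}, and all entries of patterns are below $\epsilon$.

\begin{proposition}\label{few}
\begin{enumerate}
\item Every measure on $\delta^n$ is isomorphic to an $\id$-generic measure. So there are few isomorphism types of such measures.
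\item Any two such measures have few couplings.
\item If $\mu$ is a measure on $\delta$, then there are few generic frames for $j_\mu$. Hence $j_\mu(\epsilon)<\delta$, and there are few generic frames for $j_\mu*\vec c$ whenever $\vec c$ is a sequence from $j_\mu(\epsilon)$.
\item $\wp(\delta)$ is tame. So there is a $\delta$-coding.
\end{enumerate}
\end{proposition}
\begin{proof}
1. We may take the measure $\mu$ to be on $\delta$. By Lemma \ref{generation}, $[\id]_\mu=j_\mu(H)([F]_\mu)$ for some generic frame $[F]_\mu$. Then $E=F_*\mu$ is $\id$-generic, and $H\circ F$ is the identity almost everywhere.

2. By 1 we may assume that both measures are $\id$-generic. Concatenation then identifies each coupling with an $\id$-generic measure.

3. A generic frame $[F]_\mu$ is determined by $(\id,F)_*\mu$. This is a coupling of $\mu$ with the $\id$-generic measure $F_*\mu$.

4. Consider the sets
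\[
\{H(x):x\text{ lies in }C,\ p(x)\in B,\text{ and the entries of }x\text{ are below }\overline{H(x)}\}.
\]
Here $x$ ranges over frames for $\id$ of a given shape, $H\in\mathcal H$, $C$ belongs to the tame base of Lemma \ref{kunen}(2), and $B\subseteq\epsilon^{<\omega}$. By the proof of 1 and Lemma \ref{canon}, these sets contain a base for every measure on $\delta$. They form a tame family. Indeed, membership of a given ordinal is a disjunction over few $x$, and each disjunct is a $\bD$ condition on the reals that index $H$, $C$ and $B$. For $C$ this uses Lemma \ref{limits}, and for $B$ it uses the tameness of $\wp(\kappa)$. Now apply Review \ref{rmeas}(2).
\end{proof}

\subsection{Every successor cardinal is an ultrapower}

\begin{lemma}\label{equiv}
For every measure $\mu$ on $\delta$, the four clauses of Theorem \ref{main} are equivalent for $\lambda=j_\mu(\delta)$, and $\lambda$ is a cardinal.
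\end{lemma}
\begin{proof}
Fix a $\delta$-coding. Let $\psi_\mu(x)=[f_x]_\mu$ whenever $f_x$ is defined almost everywhere. This is a norm onto $\lambda$. If $\alpha=[h]_\mu<\lambda$, then
\[
\{(x,y):\psi_\mu(x)\le\psi_\mu(y)<\alpha\}=\lim\nolimits_\mu\{(x,y):f_x(i)\le f_y(i)<h(i)\}\in\bL_\mu.
\]
Since $\bL_\mu$ is closed under complements, 2 implies 3. Clearly 3 implies 1 and 4, and each of these implies 2 by Proposition \ref{upper}.

The displayed set has at least $\alpha$ distinct sections. By Proposition \ref{upper}, the pointclass of its continuous preimages does not reach $\lambda$. So $\lambda$ does not inject into any $\alpha<\lambda$.
\end{proof}

\begin{lemma}\label{cofinal}
$\kappa'\le\sup_\mu j_\mu(\delta)$, where $\mu$ ranges over the measures on $\delta$.
\end{lemma}
\begin{proof}
Take $A\in S(\delta)$ with $\R\setminus A\notin S(\delta)$. As $\delta$ has uncountable cofinality, $A=p[U]$ for a tree on $\omega\times\delta$ in which the first ordinal of each node bounds the others. For $x\notin A$, all ranks in $U_x$ are at most $\delta$. Choose $(\mu_k)$ as in Review \ref{rhom}. Then $x\notin A$ if and only if $x$ has a certificate with $\alpha_k\le j_{\mu_k}(\delta)$ for all $k$. So $\R\setminus A$ is $\sup_kj_{\mu_k}(\delta)$-Suslin.
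\end{proof}

\begin{proposition}\label{nogaps}
If $\theta$ is a cardinal and $\delta\le\theta<\kappa'$, then $\theta^+=j_\mu(\delta)$ for some measure $\mu$ on $\delta$.
\end{proposition}
\begin{proof}
By Lemmas \ref{cofinal} and \ref{wf}, there is a $\prec$-minimal point $(J,\beta)$ whose derived measure $\mu$ satisfies $j_\mu(\delta)>\theta$. Write $j=j_\mu$. The map $k([f]_\mu)=J(f)(\beta)$ satisfies $\vec\alpha\in j(Z)\Leftrightarrow k(\vec\alpha)\in J(Z)$. So $(j*c,\gamma)$ and $(J*k(c),k(\gamma))$ have the same derived measure, and minimality gives:
\begin{itemize}
\item[$(*)$] if $\gamma<j^j_c([\id]_\mu)$, then $\{(j*c)(f)(\gamma):f\in\delta^\delta\}$ has order type at most $\theta$.
\end{itemize}

Let $G$ be the intersection of the sets $j(C)$ over all clubs $C$. It is closed. Since $j(\delta)>\delta$, the measure $\mu$ does not concentrate on a bounded set, and so $\sup j[\delta]\in G$. If $[f]_\mu>[\id]_\mu$, then $[f]_\mu\notin j(C)$ for the club $C$ of closure points of $f$. Therefore $G$ has a largest element $\xi$, and $\xi\le[\id]_\mu$.

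The ordinals $\min(j(C)\setminus(\xi+1))$ are cofinal in $j(\delta)$. Otherwise their supremum would belong to $G$, since it does not change when we use only the subclubs of a given club. So every $\eta<j(\delta)$ is at most $j(h)(\xi)$ for some $h$. Put
\[
\Xi=\sup\{j^j_c(\xi):c<j(\kappa)\}.
\]
By Lemma \ref{collapse}, every $\eta<j(\delta)$ is contained in a surjective image of $\Xi^{<\omega}$. Thus $j(\delta)\le|\Xi|^+$. Since $j(\delta)$ is a cardinal greater than $\theta$, it remains to show that $|\Xi|\le\theta$.

Fix a bijection $\delta^{<\omega}\to\delta$, and let $C$ be the club of limit points of $K$ that are closed under it. Let $c<j(\kappa)$ and $\gamma<j^j_c(\xi)$. From $\xi\in j(C)$ we get $j^j_c(\xi)\in(j*c)(C)$. By Lemma \ref{generation}, $\gamma=(j*c)(H)(x)$ for a generic frame $x$ for $j*c$ whose entries, and therefore whose code, lie below $j^j_c(\xi)$. By $(*)$, the ordinals obtained in this way from one pair $(c,x)$ form a set of order type at most $\theta$. By Proposition \ref{few}(3) there are few such pairs. So $\Xi$ injects into $\kappa\times\theta$.
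\end{proof}

A principal measure gives $j_\mu(\delta)=\delta$. So Lemma \ref{equiv} and Proposition \ref{nogaps} establish the conclusion of Theorem \ref{main} for every good level.

\subsection{Passing to the next level}

Two tuples $(D_l)_{l<n}$ and $(D'_l)_{l<n}$ of measures on $\delta$ are \emph{similar} if there is an increasing function $\sigma$, whose domain belongs to every $D_l$, with $\sigma_*D_l=D'_l$ for all $l$.

\begin{lemma}\label{similar}
There are few similarity classes.
\end{lemma}
\begin{proof}
Apply Proposition \ref{few}(1) to the product of the $D_l$. This gives an $\id$-generic measure $E$ and functions $f_l$ with $D_l=(f_l)_*E$. Record $n$, $E$, and the set of all $(l,l',E')$ such that $E'$ is a coupling of $E$ with itself and $f_l(x)\le f_{l'}(x')$ for $E'$-almost all $(x,x')$. The record depends only on $E$ and the ordinals $[f_l]_E$, so the possible records can be wellordered. There are few $E$, and each has few couplings with itself. By Review \ref{rmeas} there are few records.

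Suppose $(f_l)$ and $(f'_l)$ have the same record. Then the set of $(x,x')$ such that
\[
f_l(x)\le f_{l'}(x')\iff f'_l(x)\le f'_{l'}(x')\qquad\text{for all }l,l'
\]
belongs to every coupling of $E$ with itself. By Review \ref{rmeas}(1), it contains $X\times X$ for some $X\in E$. So $\sigma(f_l(x))=f'_l(x)$, for $x\in X$, defines a similarity.
\end{proof}

\begin{lemma}\label{largepatterns}
If $\mu$ is a measure on $\delta$, then the frames for $j_\mu$ have few patterns.
\end{lemma}
\begin{proof}
By Proposition \ref{few}(3) there are few choices for $\vec a$ and the $\vec c_l$. Fix them, and let $J_l=j_\mu*\vec c_l$.

First we show that a given measure $D$ is derived from few points $(J_l,\theta)$. By Lemma \ref{generation}, $\theta=J_l(H)(x)$ for one of the few generic frames $x$. So $\theta$ is determined by $x$ and the derived measure of $(x,\theta)$. The latter is one of the few couplings of the derived measure of $x$ with $D$.

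Now suppose $e$ places a frame at its pattern $\vec\theta$, and let $D_l$ be the derived measure of $(J_l,\theta_l)$. It suffices to show that there are few possibilities for $(D_l)$. We attach a measure $E_l$ to each $D=D_l$.
\begin{itemize}
\item If $[\id]_D$ is not a limit, let $E_l=D$.
\item If $[\id]_D$ has cofinality $\omega$, let $E_l=D$. Representatives of a cofinal sequence give a ladder system on a set $G_l\in D$.
\item Otherwise take a measure $W$ on $[\id]_D$ containing all final segments, and let $E_l$ consist of the $Y$ such that $\beta+1\in j_D(Y)$ for $W$-almost all $\beta$.
\end{itemize}
In each case $Y\in E_l$ implies $\cl(Y)\in D_l$. Let $G$ be the union of the set of nonlimit ordinals and the sets $G_l$. Then $G$ belongs to every $E_l$, and $e[G]$ carries a ladder system.

We claim that whenever $Y$ belongs to every $E_l$,
\begin{equation}
\ot(Y\cap\alpha)\le\alpha\le\ot(Y\cap\alpha)+1\quad\text{for each $l$ and $D_l$-almost all }\alpha.\tag{$\dagger$}
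\end{equation}
The first inequality is trivial. For the second we may shrink $Y$ so that $Y\subseteq G$. Let $\pi$ be the transitive collapse of $\cl(Y)$. The isolated points of $\cl(Y)$ lie in $G$, so $e\circ\pi^{-1}$, extended if necessary, is admissible. It places the frame at the ordinals $J_l(\pi)(\theta_l)\le\theta_l$. By the minimality of $\vec\theta$, $\pi(\alpha)=\alpha$ for $D_l$-almost all $\alpha$. Taking the closure of a set raises its order type by at most one, so $\pi(\alpha)\le\ot(Y\cap\alpha)+1$. This proves $(\dagger)$.

Suppose two tuples $(D_l,E_l)_l$ and $(D'_l,E'_l)_l$ satisfy $(\dagger)$ and are similar via $\sigma$. Apply $(\dagger)$ to the domain and to the range of $\sigma$. It follows that $\sigma(\alpha)$ differs from $\alpha$ by at most one for $D_l$-almost all $\alpha$. So there are at most three possibilities for $D'_l$, given $D_l$. Lemma \ref{similar} completes the proof.
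\end{proof}

\begin{proposition}\label{next}
The level $\delta'$ is good.
\end{proposition}
\begin{proof}
Since $\wp(\delta)$ is tame and $\bD\subseteq\bD_{\delta'}$, Proposition \ref{good}(1) at the level $\delta'$ shows that there are at most $\kappa'$ measures on $\delta^{<\omega}$.

Let $\nu$ be a measure on $\kappa'$. Since $\kappa'$ has cofinality $\omega$, Lemma \ref{cofinal} shows that $\nu$ concentrates on some $j_\mu(\delta)$. By Proposition \ref{few}(1), we may take $\mu$ from a fixed set with few members. Let $J=j_\nu\circ j_\mu$ and $\beta=[\id]_\nu$. By Lemma \ref{generation}, $\beta=J(H)(x)$ for a generic frame $x=[F]_\nu$ for $J$. The measure $E=F_*\nu$ is $j_\mu$-generic. By Proposition \ref{few}(4) and Lemmas \ref{largepatterns} and \ref{canon}, there are few possibilities for $E$.

Let $D$ be the derived measure of the tuple $(x,\beta)$ under $J$. If $H'$ is any partial function whose graph belongs to $D$, then $j_\mu(H')(F(\alpha))=\alpha$ for $\nu$-almost all $\alpha$, and hence $\nu=j_\mu(H')_*E$. There is such a function, namely $H$. So $\nu$ is determined by $(\mu,E,D)$, and there are at most $\kappa'$ such triples.
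\end{proof}

By Propositions \ref{good}(3) and \ref{next}, every grounded level is good. This finishes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\lambda$ be the least $\bG$-unreachable ordinal. It is a cardinal, and Theorem \ref{main}, applied to $\delta$ and $\delta'$, gives $\delta<\lambda\le\delta'$. If $j_\mu(\delta)<\lambda$, then $\bL_\mu\subseteq\bG$ by Lemma \ref{equiv}. So $\bG$ contains the sets $\{x:\psi_\mu(x)\le\alpha\}$ for all such $\mu$ and all $\alpha<j_\mu(\delta)$. These sets form a wellorderable family, and by Proposition \ref{nogaps} it would have at least $\lambda$ members if $\lambda$ were a limit cardinal. Hence $\lambda$ is a successor cardinal, and the formula follows from Theorem \ref{main}. The last assertion holds because each $\bL_\mu$ is closed under complements.
\end{proof}

\end{document}
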